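\documentclass[a4paper,10pt,reqno]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=2.6cm]{geometry}
\usepackage[colorlinks=true]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\sym}{\mathfrak{S}}
\newcommand{\eu}{\mathfrak{e}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\hh}{\mathbf{h}}
\newcommand{\dd}{\mathrm{d}}
\DeclareMathOperator{\dlog}{dlog}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[Counting factors of two]{Counting factors of two for asymptotically tight bounds in the Grünbaum--Hadwiger--Ramos problem}
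\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the asymptotics of the Grünbaum--Hadwiger--Ramos problem.
Let $\Delta(j,k)$ be the least dimension in which any $j$ masses can be cut into $2^k$ equal parts by $k$ hyperplanes. Then
\[
\Delta(j,k)\le \tfrac{2^k-1}{k}\,j+2^{k+1}\bigl(\log_2 j+3k\log_2(5k)\bigr).
\]
It follows that the lower bound $\frac{2^k-1}{k}j$ of Avis and Ramos is asymptotically tight as $j+k\to\infty$. The previous upper bounds exceed it by a factor of order $k$. For every $k\ge2$ we also show that a term of order $\log j$ is necessary for almost all $j$.

Both results rest on the dyadic valuations of the coefficients of a polynomial. The earlier upper bounds correspond to the parities of these coefficients.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $k\ge2$ and $q:=2^k-1$. Every nonempty set $a\subseteq[k]$ defines a linear form $\ell_a=\sum_{i\in a}x_i$. The product of these forms has degree $q$, and modulo $2$ it is the Moore determinant:
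\begin{equation}\label{Eq:Moore}
f:=\prod_{\emptyset\ne a\subseteq[k]}\ell_a\quad\equiv\quad
P:=\sum_{\sigma\in\sym_k}x_{\sigma(1)}\,x_{\sigma(2)}^2\cdots x_{\sigma(k)}^{2^{k-1}}\pmod 2 .
\end{equation}
By a theorem of Kliem~\cite[Thm.~1.1]{Kliem}, $P$ is also congruent to the polynomial that enumerates $k$-bit Gray codes with a fixed first vertex by their transition counts.

We look for monomials of $f^m$ whose exponents are all close to the average $qm/k$. Odd coefficients are of little use here, since by~\eqref{Eq:Moore} they only occur at monomials with an exponent above $2^{k-2}m$. However, we will see that some nearly balanced coefficient contains only logarithmically many factors of two. For $k=2$ this is Kummer's bound for binomial coefficients.

\begin{theorem}\label{Thm:Coeff}
Let $k\ge2$, $n\geq1$ and $m\ge N\ge1$ be integers with
\[
kn>q(m+k-1)\qquad\text{and}\qquad 2^N>\bigl((5k)^kn\bigr)^{k-1}.
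\]
Then $f^m$ does not lie in the ideal $(2^N,x_1^n,\dots,x_k^n)$ of $\Z[x_1,\dots,x_k]$.
\end{theorem}

In the other direction, for most exponents $m$ all nearly balanced coefficients of $P^{km}$ do contain logarithmically many factors of two; see Proposition~\ref{Prop:Divisible}. These two facts control a classical mass partition problem.

\bigskip

By a mass we mean a nonzero finite Borel measure on $\R^d$ for which all affine hyperplanes are null sets. We say that $k$ hyperplanes equipart a mass if the $2^k$ orthants they define have equal measure. The Grünbaum--Hadwiger--Ramos problem asks for the least dimension $\Delta(j,k)$ in which any $j$ masses are equiparted by some common $k$ hyperplanes. Its history is surveyed in~\cite{BFHZ2018}.

Masses on the moment curve give the lower bound of Avis~\cite{Avis} and Ramos~\cite{Ramos},
\[
\Delta(j,k)\ge\Bigl\lceil\frac{2^k-1}{k}\,j\Bigr\rceil ,
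\]
and Ramos conjectured equality. Equality holds for $k=1$, for $k=2$ if $j$ is within one of a power of two, and for $k=3$ if $j\in\{1,2,4\}$; see~\cite{BFHZ2016}. The conjecture was recently disproved: Soberón~\cite{Soberon} showed $\Delta(1,4)=5$, and Frick~\cite{Frick} showed $\Delta(4n-2,2)\ge6n-2$ for $n\ge2$. Both results exceed the conjectured value by one.

The general upper bounds are much further away:
\[
\Delta(2^n+r,k)\le2^{n+k-1}+r\quad\text{for }1\le r\le2^n,\qquad \Delta(1,k)\le2^{k-2}+1 .
\]
The case $r<2^n$ is due to Mani-Levitska, Vrećica \& Živaljević~\cite{Mani}, the remaining cases to Kliem~\cite{Kliem}. These bounds are larger than $2^{k-2}j$, so they leave a gap of a factor at least $k/4$. We close this gap and find the order of the second term.

\begin{theorem}\label{Thm:Main}
Let $k\ge2$.
\begin{enumerate}
\item\label{Main:Upper} For all $j\ge1$,
\[
\Delta(j,k)\le\frac{2^k-1}{k}\,j+2^{k+1}\bigl(\log_2j+3k\log_2(5k)\bigr).
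\]
\item\label{Main:Lower} There is a constant $c_k>0$ such that for all $j$ in a set of natural density one,
\[
\Delta(j,k)\ge\frac{2^k-1}{k}\,j+c_k\log_2j .
\]
\end{enumerate}
\end{theorem}

The Hadwiger--Ramos inequality $\Delta(j,k)\le\Delta(2j,k-1)$, see~\cite{BFHZ2018}, carries the upper bound over to small $j$. We list some consequences.

\begin{corollary}\label{Cor:Main}\
\begin{enumerate}
\item $\Delta(j,k)=\bigl(1+O(\frac{\log k}{k})\bigr)\frac{2^k-1}{k}j$ as $k\to\infty$, uniformly in $j\ge1$.
\item $\Delta(j,k)\big/\bigl(\frac{2^k-1}{k}j\bigr)\to1$ as $j+k\to\infty$.
\item $\Delta(1,k)\sim2^k/k$, compared with the upper bound $2^{k-2}+1$ of~\cite{Kliem}.
\item $\Delta(1,17)\le30621$, compared with $32769$ in~\cite{Kliem}.
\item $\Delta(2^n+2,2)=\frac32\cdot2^n+O(n)$, compared with $2\cdot2^n+2$ in~\cite{Mani}.
\item $\Delta(2^n+1,3)=\frac73\cdot2^n+O(n)$, compared with $4\cdot2^n+1$ in~\cite{Mani}.
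\item For every $k\ge2$, the Ramos conjecture fails for almost all $j$, by a margin of order exactly $\log j$.
\end{enumerate}
\end{corollary}

The bound of~\cite{Mani} comes from an Euler class in cohomology modulo $2$, which is $f^j$. We take the Euler class in Morava $E$-theory of height $k$, where a factor of two in a coefficient costs only two masses. For $k=2$ this is the mechanism behind the non-immersion theorem of Davis~\cite{Davis}, who used Brown--Peterson cohomology. For the lower bound we construct equivariant maps on Stiefel manifolds and show that they can be replaced by test maps of actual masses. As in~\cite{Soberon,Frick}, a Gaussian forces the hyperplanes to be orthogonal.

We do not determine $\Delta(j,k)$ exactly, and the constants in front of $\log_2j$ in the two parts of Theorem~\ref{Thm:Main} are far apart. When $j$ and $k$ are both small, the earlier upper bounds remain better.

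\section{Counting factors of two}

Suppose that $f^m\in(2^N,x_1^n,\dots,x_k^n)$. Dividing by $f^m$ gives an algebraic partition of unity. We will show that it contradicts Stokes' formula for a suitable integral with values in $\Lambda:=\Z/2^N$.

\subsection{Forms with bounded poles}
Let $\mathcal A=\Lambda[x_1,\dots,x_k][1/f]$. Give $x_i$ and $\dd x_i$ degree one, and let $\Omega=\bigoplus_r\Omega^r$ be the complex of differential forms over $\mathcal A$ that are homogeneous of degree zero.

\begin{definition}
Let $\Omega_M\subseteq\Omega$ be spanned by the forms $h\,\dd x_{i_1}\wedge\dots\wedge\dd x_{i_r}/(\ell_{a_1}\cdots\ell_{a_M})$, where $h$ is a homogeneous polynomial of degree $M-r$ and the $a_i$ may repeat. A form is \emph{logarithmic} if it is a $\Lambda$-linear combination of wedge products of the forms $\dlog\ell_a=\dd\ell_a/\ell_a$. The logarithmic $0$-forms are the constants.
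\end{definition}

We have $\Omega_M\subseteq\Omega_{M+1}$ and $\Omega_M\wedge\Omega_{M'}\subseteq\Omega_{M+M'}$. Since $2^N=0$, expanding geometric series shows the following.
\begin{itemize}
\item[(A)] If the $M$ denominators are replaced by linear forms congruent to them modulo $2$, the resulting form lies in $\Omega_{M+N}$.
\item[(B)] The substitution $\varphi\colon x_i\mapsto x_i^2$ satisfies $\varphi(\ell_a)\equiv\ell_a^2\pmod 2$. It induces a chain map of $\Omega$ with $\varphi(\Omega_M)\subseteq\Omega_{2M+2N}$.
\end{itemize}

The next lemma is a version of Brieskorn's theorem~\cite{Brieskorn} with control of the denominators. Estimates of this kind, and the use of Frobenius after it, are standard in $p$-adic cohomology; compare~\cite{AKR}.

\begin{lemma}\label{Lem:Log}
Let $M'=M+k(N+1)$ and let $L\in\Lambda$ be divisible by each of $1,\dots,M'$. If $\beta\in\Omega^r_M$ is closed, then $L\beta=\eta+\dd\beta'$ with $\eta$ logarithmic and $\beta'\in\Omega^{r-1}_{M'}$.
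\end{lemma}
\begin{proof}
We induct on the number $k\geq0$ of variables, the case $k=0$ being trivial. Put $z=x_k$ and $z_a=z+\ell_a$ for $a\subseteq[k-1]$, with $\ell_\emptyset=0$. For $a\ne b$ the difference $z_b-z_a\equiv\ell_{a\triangle b}\pmod2$ is a unit of the ring $\mathcal A'$ belonging to $x_1,\dots,x_{k-1}$. By partial fractions, every form over $\mathcal A$ is uniquely a sum of components of the types
\begin{enumerate}
\item[(i)] $w^i(\alpha+\dlog w\wedge\alpha')$, where either $w=z$ and $i\ge1$, or $w=z_a$ and $i\le-1$,
\item[(ii)] $\alpha$, and $\dlog z_a\wedge\alpha'$ for $a\subseteq[k-1]$,
\end{enumerate}
where $\alpha,\alpha'$ are forms over $\mathcal A'$. This is a decomposition into subcomplexes, so all components of $\beta$ are closed.

To compute them, apply the identity $\frac1{z_az_b}=\frac1{z_b-z_a}\bigl(\frac1{z_a}-\frac1{z_b}\bigr)$ until each denominator involves at most one $z_a$. This preserves the number of linear factors in the denominator. Then expand the numerator in $z_a$ and $\dd z_a$, rewrite the polynomial part in $z$ and $\dd z$, and apply~(A). We find that only exponents $|i|\le M$ occur and that every term has at most $M+N$ denominators.

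A closed component $\omega$ of type~(i) satisfies $\dd\alpha'=i\alpha$. Hence $i\omega=\dd(w^i\alpha')$, and $L\omega\in\dd\Omega_{M+N}$. In the components of type~(ii), the forms $\alpha$ and $\alpha'$ are closed and of degree zero. The induction hypothesis applies to them with $M+N$ in place of $M$. After multiplication by $\dlog z_a$, the resulting primitives have at most $M+N+(k-1)(N+1)+1=M'$ denominators.
\end{proof}

\begin{lemma}\label{Lem:Theta}
Let $M\ge\max(k,N+1)$ and let $L\in\Lambda$ be divisible by each of $1,\dots,2kM$. Define chain maps
\[
\Theta_0=L,\qquad\Theta_r=L(\varphi-2^r)\quad\text{for }1\le r\le k .
\]
Then $\Theta_r(\Omega_M)\subseteq\Omega_{5kM}$. If $\beta\in\Omega^r_{kM}$ is closed, then $\Theta_r\beta$ is constant for $r=0$ and lies in $\dd\Omega^{r-1}_{5kM}$ for $r\ge1$.
\end{lemma}
\begin{proof}
The inclusion follows from~(B). Lemma~\ref{Lem:Log} gives $L\beta=\eta+\dd\beta'$ with $\beta'\in\Omega_{2kM}$. This settles $r=0$. For $r\geq1$ we have $(\varphi-2^r)\beta'\in\Omega_{4kM+2N}\subseteq\Omega_{5kM}$, so it remains to treat $\eta=\eta_1\wedge\dots\wedge\eta_r$ with $\eta_l=\dlog\ell_{a_l}$.

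Write $\varphi(\ell_{a_l})=\ell_{a_l}^2(1+2u_l)$ with $u_l\in\Omega^0_2$, and put $g_l=\sum_{i\ge1}(-1)^{i-1}\frac{2^i}{i}u_l^i$. The terms with $i\ge2N$ vanish, so $g_l\in\Omega^0_{4N}$. Since $\varphi\eta_l=2\eta_l+\dd g_l$, we get
\[
(\varphi-2^r)\eta=\dd\sum_{l=1}^r(-1)^{l-1}2^{r-l}g_l\,\varphi(\eta_1\wedge\dots\wedge\eta_{l-1})\wedge\eta_{l+1}\wedge\dots\wedge\eta_r .
\]
The sum lies in $\Omega_{6N+2k}\subseteq\Omega_{5kM}$.
\end{proof}

\subsection{Integration over the permutohedron}
Let $\Pi$ be the permutohedron of dimension $k-1$. Its facets $\Pi_I$ are indexed by the sets $\emptyset\ne I\subsetneq[k]$. A family of facets has a common point exactly if the index sets form a chain, and in this way faces correspond to chains. We orient the faces and write $[F:F']$ for the incidence numbers.

\begin{definition}
Let $F$ be the face of the chain $I_1\subsetneq\dots\subsetneq I_s$, and let $\beta\in\Omega$. Multiply each $x_i$ and $\dd x_i$ by $\prod_{l\colon i\in I_l}t_l$. This turns each $\ell_a$ into a monomial in $t_1,\dots,t_s$ times a unit of $\mathcal A[[t_1,\dots,t_s]]$, whose constant term is some $\ell_{a'}$. Hence $\beta$ becomes a Laurent series in $t_1,\dots,t_s$. We denote its constant term by $\pi_F\beta$, and write $\pi_I$ if $F=\Pi_I$.
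\end{definition}

The maps $\pi_F\colon\Omega\to\Omega$ commute with $\dd$ and $\varphi$. Each $\pi_I$ is idempotent, and $\pi_F$ is the composite of $\pi_{I_1},\dots,\pi_{I_s}$ in any order. Thus $\pi_{F'}\pi_F=\pi_{F'}$ for $F'\subseteq F$. For a vertex $v$, the image $\pi_v\Omega^0$ consists of Laurent polynomials of degree zero in each variable, so it is $\Lambda$.

Moreover, $\pi_F(\Omega_M)\subseteq\Omega_{kM}$. Indeed, $M$ denominators contribute a monomial of total degree at least $-(k-1)M$ in the $t_l$, and each further denominator in the geometric series raises this degree.

\begin{proposition}\label{Prop:Integral}
Let $M\ge\max(k,N+1)$, and let $L$ be the largest power of two not exceeding $(5k)^{k-1}M$. There are linear maps $\int_F\colon\Omega^{\dim F}\to\Lambda$, one for each nonempty face $F$ of $\Pi$, such that
\begin{enumerate}
\item $\int_F\beta=\int_F\pi_F\beta$ for all $\beta$,
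\item $\int_F\dd\beta=\sum_{F'}[F:F']\int_{F'}\beta$ for all $\beta\in\Omega_M^{\dim F-1}$,
\item $\int_v1$ is the same for all vertices $v$, and equals $L^{k-1}$ times an odd number.
\end{enumerate}
\end{proposition}
\begin{proof}
Put $M_r=(5k)^{k-1-r}M$. In $\Lambda$, the element $L$ is divisible by each of $1,\dots,M_0$. For $r=0,\dots,k-1$ we construct maps for the faces of dimension at most $r$ that satisfy (1)--(3) with $M_r$ in place of $M$ and $L^r$ in place of $L^{k-1}$. For $r=0$ we take $\int_v=\pi_v$.

Suppose that the maps are given for some $r<k-1$. For $\dim F\le r$ put $\int'_F=\int_F\circ\,\Theta_r$. As $\Theta_r$ commutes with $\dd$ and all $\pi_F$, sends $\Omega_{M_{r+1}}$ into $\Omega_{M_r}$, and sends $1$ to an odd multiple of $L$, these maps have the required properties.

Now let $\dim F=r+1$. We claim that
\begin{equation}\label{Eq:Stokes}
\pi_F\,\dd\beta\longmapsto\sum_{F'}[F:F']\int_{F'}\Theta_r\beta\qquad\bigl(\beta\in\Omega^r_{M_{r+1}}\bigr)
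\end{equation}
is well defined. If $\pi_F\dd\beta=0$, then $\bar\beta=\pi_F\beta\in\Omega_{kM_{r+1}}$ is closed, and by~(1) we may replace $\beta$ by $\bar\beta$ in the sum. We apply Lemma~\ref{Lem:Theta}. For $r=0$ the function $\Theta_0\bar\beta$ is constant, and the sum vanishes by~(3). For $r\ge1$ we have $\Theta_r\bar\beta=\dd\beta'$ with $\beta'\in\Omega_{M_r}$, and by~(2) the sum is $\sum_{F',F''}[F:F'][F':F'']\int_{F''}\beta'=0$. This proves the claim.

The ring $\Lambda$ is an injective module over itself, so~\eqref{Eq:Stokes} extends to a linear map $\Omega^{r+1}\to\Lambda$. We define $\int'_F$ as $\pi_F$ followed by this extension.
\end{proof}

\subsubsection{Proof of Theorem~\ref{Thm:Coeff}}
Suppose that $f^m=\sum_ih_ix_i^n$ in $\Lambda[x_1,\dots,x_k]$, with homogeneous $h_i$. Write $x_I=\prod_{i\in I}x_i$. Let $\mathcal F^p$ be the free $\Lambda[x_1,\dots,x_k]$-module with basis $f^{-m-p}\dlog x_{i_1}\wedge\dots\wedge\dlog x_{i_p}$, where $i_1<\dots<i_p$. Then $\dd(x_I^n\mathcal F^p)\subseteq x_I^n\mathcal F^{p+1}$.

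For fixed $p$, the modules $\bigoplus_{|I|=s}x_I^n\mathcal F^p$ form a complex, whose differential $\partial$ is the alternating sum of the inclusions. This is the Koszul complex of the regular sequence $x_1^n,\dots,x_k^n$, so it is exact at $s\ge1$. Starting from $c_1=(h_ix_i^n/f^m)_i$, we therefore find elements of degree zero
\[
c_s=(c_I)_{|I|=s}\in\bigoplus_{|I|=s}x_I^n\mathcal F^{s-1}\qquad\text{with}\qquad\partial c_1=1,\quad\partial c_{s+1}=\dd c_s\quad(1\le s<k).
\]
Nonzero homogeneous elements of $x_{[k]}^n\mathcal F^{k-1}$ have degree at least $kn-q(m+k-1)>0$. Hence $c_k=0$. The other $c_I$ have at most $q(m+k-2)+k-2$ denominators, so they lie in $\Omega_M$ for $M:=kn$. Note that $M\ge\max(k,N+1)$.

Let $\emptyset\ne J\subseteq I\subsetneq[k]$. The Laurent series that defines $\pi_Jc_I$ has order at least
\[
n|J|-(2^{|J|}-1)(m+k-1).
\]
This number is positive, because $(2^s-1)/s$ increases with $s$. So $\pi_Jc_I=0$.

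By Proposition~\ref{Prop:Integral}, a form $\beta\in\Omega^r_M$ defines a cellular cochain $\int\beta\in C^r(\Pi;\Lambda)$ with $\delta\int\beta=\int\dd\beta$. We have just seen that $\int c_I$ vanishes on $K_I:=\bigcup_{\emptyset\ne J\subseteq I}\Pi_J$. Thus we obtain
\[
u_s:=\textstyle\int c_s\in\bigoplus_{|I|=s}C^{s-1}(\Pi,K_I;\Lambda)\qquad\text{with}\qquad\delta u_s=\partial u_{s+1}\quad(1\le s<k),
\]
where $u_k=0$. The nerve of the facets that make up $K_I$ is a cone with apex $I$. So $K_I$ is contractible and $C^*(\Pi,K_I;\Lambda)$ is acyclic.

Put $v_k=0$. For $s=k-1,\dots,1$ in turn, $u_s-\partial v_{s+1}$ is a cocycle, and hence equals $\delta v_s$ for some $v_s\in\bigoplus_{|I|=s}C^{s-2}(\Pi,K_I;\Lambda)$. For $s=1$ this says $u_1=\partial v_2$. Therefore $\int1=\partial u_1=0$, which means that $L^{k-1}=0$ in $\Lambda$. So $2^N\le L^{k-1}\le((5k)^kn)^{k-1}$, contrary to the assumption. \qed

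\subsection{Highly divisible coefficients}
Let $g=P^k/(x_1\cdots x_k)^q$. Fix an integer $w=w(k)$ with $2^{w-1}\ge3kq$. All exponents in $g$ have absolute value at most $2^{w-1}$. The constant term of $g$ counts certain $k$-tuples of permutations. As $\sym_k$ acts freely on these tuples, it is even.

\begin{definition}
A position $l\ge w$ is \emph{isolated} in $m$ if the binary digit of $m$ at $2^l$ is one and the $w$ digits on either side of it are zero.
\end{definition}

The following proof uses the ghost terms of Mellit \& Vlasenko~\cite{MV}.

\begin{proposition}\label{Prop:Divisible}
Let $t\ge0$ and suppose that $m$ has at least $2\kappa$ isolated positions. If $\|\alpha\|_\infty\le2^{t+w-1}$, then the coefficient of $x^\alpha$ in $g^{2^tm}$ is divisible by $2^\kappa$.
\end{proposition}
\begin{proof}
Put $g_0=g$ and $g_i=2^{-i}\bigl(g^{2^i}-\varphi(g)^{2^{i-1}}\bigr)$ for $i\ge1$. These Laurent polynomials are integral, since $g^2\equiv\varphi(g)\pmod2$. They satisfy $g^{2^l}=\sum_{i=0}^l2^i\varphi^{l-i}(g_i)$. The exponents in $\varphi^{l-i}(g_i)$ are divisible by $2^{l-i}$ and have absolute value at most $2^{l+w-1}$.

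Let $l$ run over the positions of the ones in $2^tm$. Then $g^{2^tm}$ is a sum of terms $2^S\prod_l\varphi^{l-i_l}(g_{i_l})$ with $S=\sum_li_l$. Fix such a term. Call an isolated position $l\ge t+w$ of $2^tm$ \emph{good} if $i_l=0$ and $l'-i_{l'}>l+w$ for all ones at positions $l'>l$. A given $l'$ violates the second condition for at most $i_{l'}$ isolated positions, and at most $S$ positions violate the first. So at least $2\kappa-2S$ positions are good.

Choose a monomial from each factor such that the product is $x^\alpha$. Let $l$ be good and let $2^l\gamma$ be the exponent vector chosen there. The higher positions contribute a multiple of $2^{l+w+1}$. The lower positions contribute a vector $\gamma'$ with $\|\gamma'\|_\infty<2^{l-1}$. Then $\gamma'-\alpha$ is divisible by $2^l$ and has norm less than $2^l$, so it is zero. Hence $2^{w+1}$ divides $\gamma$, which forces $\gamma=0$.

Thus each good position contributes the constant term of $g$ as a factor. The coefficient of $x^\alpha$ in our term therefore has dyadic valuation at least $S+\max(0,2\kappa-2S)\ge\kappa$.
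\end{proof}

\section{Reduction of the upper bound to coefficients}

Let $V=(\Z/2)^k$. For $a\subseteq[k]$ let $L_a$ be the tensor product of the real sign representations of the factors $i\in a$. Then $U=\bigoplus_{a\ne\emptyset}L_a$ is the space of functions with sum zero on the $2^k$ orthants. We use the same letters for the associated vector bundles.

Let $E$ be Morava $E$-theory of height $k$ with residue field $\F_2$. We need the following standard facts; for the second see~\cite[Section~5]{HKR}.
\begin{itemize}
\item $E$ is multiplicative, complex oriented and $2$-periodic, with $E^0=\Z_2[[u_1,\dots,u_{k-1}]]$ and $E^1=0$. In the series $[2](t)$ of its formal group law, the coefficient of $t^{2^k}$ is a unit and the lower coefficients generate the maximal ideal of $E^0$.
\item $E^1(BV)=0$, and $A:=E^0(BV)=E^0[[x_1,\dots,x_k]]/([2](x_1),\dots,[2](x_k))$ is a finite free $E^0$-module. Here $x_i$ is the Euler class of $L_{\{i\}}\otimes\C$.
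\end{itemize}
In this section $x_a$ denotes the Euler class of $L_a\otimes\C$, which is the formal sum of the $x_i$ with $i\in a$. The Euler class of $U\otimes\C$ is $\eu=\prod_{a\ne\emptyset}x_a$. Put $D=A/\operatorname{Ann}(\eu)$. This is Drinfeld's ring of level structures, and we recall his argument for its regularity.

\begin{lemma}[{See \cite[\S4]{Drinfeld}}]\label{Lem:Drinfeld}
$D$ is a complete regular local ring of dimension $k$ with maximal ideal $\mm=(x_1,\dots,x_k)$ and residue field $\F_2$. In $D$, the element $2$ is a unit multiple of $\eu$.
\end{lemma}
\begin{proof}
The derivative of $[2](t)$ is twice a unit. So $A[\frac12]$ is étale over $E^0[\frac12]$, the ring $A$ is reduced, and $\eu$ is not a zero divisor in $D$. Over an algebraic closure of the fraction field of $E^0$, the $2^k$ distinct roots of $[2](t)$ form a group $(\Z/2)^k$. A basis of this group defines a map from $D$ to a field that is injective on $E^0$. So $D$ is a finite local extension of $E^0$ and has dimension $k$.

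The $2^k$ elements $x_a\in D$ are roots of $[2](t)$. For $a\neq b$ the difference $x_a-x_b$ is a unit multiple of $x_{a\triangle b}$, so it is not a zero divisor. By Weierstrass preparation, $[2](t)$ is a unit multiple of $\prod_a(t-x_a)$ in $D[[t]]$. The linear coefficients give the claim about $2$. The coefficients below $t^{2^k}$ show that $(x_1,\dots,x_k)$ contains the maximal ideal of $E^0$, so it is the maximal ideal of $D$.
\end{proof}

Yoshida~\cite{Yoshida} describes $D$ by one equation involving formal sums. We need coordinates in which these sums are linear.

\begin{lemma}\label{Lem:Linear}
There are unit multiples $y_i$ of the $x_i$ such that $D=\Z_2[[y_1,\dots,y_k]]/(2-f(y))$.
\end{lemma}
\begin{proof}
We have $x_a\equiv\sum_{i\in a}x_i\pmod{\mm^2}$. So the $x_a$ with $a\ne\emptyset$ are pairwise non-associate primes of the factorial ring $D$. Each of them divides $2$. We construct elements $y_i\in x_i(1+\mm)$ such that $x_a$ divides the ordinary sum $y_a:=\sum_{i\in a}y_i$ for all $a$.

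Put $y_1=x_1$, and suppose that $y_1,\dots,y_{i-1}$ are given. Consider the interpolation polynomial
\[
h(t)=\sum_{a\subseteq[i-1]}y_a\prod_{b\subseteq[i-1],\ b\ne a}\frac{t-x_b}{x_a-x_b}.
\]
Its summands have at most simple poles, at the primes $x_c$ with $\emptyset\ne c\subseteq[i-1]$. Modulo $x_c$ we have $x_a\equiv x_{a\triangle c}$ and $y_a\equiv y_{a\triangle c}$. So the poles of the summands for $a$ and $a\triangle c$ cancel, and $h\in D[t]$.

Put $y_i=h(x_i)$. From $h(0)=0$ and $h(x_1)=x_1$ we get $h(t)=th_1(t)$ with $h_1(x_1)=1$. Thus $y_i\in x_i(1+\mm)$. For $a\subseteq[i-1]$, the element $x_{a\cup\{i\}}$ is associate to $x_i-x_a$, which divides $h(x_i)-h(x_a)=y_i-y_a$. It also divides $2y_a$, and hence $y_i+y_a$. This completes the construction.

Since $y_a\equiv x_a\pmod{\mm^2}$, each $y_a$ is a unit multiple of $x_a$. By Lemma~\ref{Lem:Drinfeld} we get $f(y)=2u$ with $u\in1+\mm$. As $q$ is odd, $u$ has a $q$-th root. Dividing all $y_i$ by this root gives $f(y)=2$. We obtain a surjection $\Z_2[[y]]/(2-f(y))\to D$ of regular local rings of dimension $k$, which must be an isomorphism.
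\end{proof}

\begin{lemma}\label{Lem:Kernel}
Let $V$ act on $Y=(S^{2n-1})^k$ by the antipodal maps of the factors. If $z\in A$ maps to zero in $E^0(Y/V)$, then $\eu^{k-1}z\in(x_1^n,\dots,x_k^n)$.
\end{lemma}
\begin{proof}
The $i$-th factor of $Y$ is the unit sphere of $W_i=L_{\{i\}}\otimes\C^n$, and $W_i$ has Euler class $x_i^n$. So $\Sigma^kY_+$ is the smash product of the mapping cones of the inclusions $S^0\to S^{W_i}$. Filter each cone by its subspace $S^{W_i}$, and apply Borel $E$-cohomology to the product filtration. By the Thom isomorphism, we get a spectral sequence of $A$-modules converging to $E^*(Y/V)$ whose first page is the Koszul complex of $x_1^n,\dots,x_k^n$ over $A$, repeated periodically.

Let $H_s$ be the homology of this complex. The edge map is the natural map $H_0=A/(x_1^n,\dots,x_k^n)\to E^0(Y/V)$. Its kernel is filtered by the images of the differentials $d_2,\dots,d_k$, which are subquotients of $H_2,\dots,H_k$. Multiplication by $\eu$ on $A$ factors through $D$, where $x_1^n,\dots,x_k^n$ is a regular sequence. So $\eu$ annihilates $H_s$ for $s>0$, and $\eu^{k-1}$ annihilates the kernel.
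\end{proof}

\begin{proposition}\label{Prop:Reduction}
Let $j,n,N\ge1$ and $m=\lceil j/2\rceil+k+N-2$. If $f^m\notin(2^N,x_1^n,\dots,x_k^n)$ in $\Z[x_1,\dots,x_k]$, then $\Delta(j,k)\le2n-1$.
\end{proposition}
\begin{proof}
Suppose that some $j$ masses on $\R^{2n-1}$ have no equipartition. The sphere $S^{2n-1}$ parametrizes the oriented affine hyperplanes, together with two hyperplanes at infinity. The deviations of the orthant measures from their means define the usual $V$-equivariant test map $Y\to U^j\setminus\{0\}$; see~\cite{Mani}. Since $U^j\subseteq(U\otimes\C)^{\lceil j/2\rceil}$, the class $\eu^{\lceil j/2\rceil}$ vanishes on $Y/V$.

Put $\mu=\lceil j/2\rceil+k-1$. By Lemmas~\ref{Lem:Kernel} and~\ref{Lem:Drinfeld}, we have $2^\mu\in(x_1^n,\dots,x_k^n)D$. By Lemma~\ref{Lem:Linear}, this means $2^\mu=(2-f)b$ for some $b$ in the torsion-free graded ring $B=\Z_2[y]/(y_1^n,\dots,y_k^n)$. As $f$ is nilpotent in $B$, we have
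\[
b=\sum_{i\ge0}2^{\mu-i-1}f^i\qquad\text{in }B[\tfrac12].
\]
The summands have distinct degrees, so each lies in $B$. For $i=m=\mu+N-1$ this gives $f^m\in2^NB$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Thm:Main}~\eqref{Main:Upper}]
Put $T=\log_2j+3k\log_2(5k)$ and
\[
N=\lceil(k-1)T\rceil,\qquad m=\lceil j/2\rceil+k+N-2,\qquad n=\lfloor q(m+k-1)/k\rfloor+1 .
\]
Then $n\le2^k(j+2k+N)\le2^k(5k)^3j$. Since $2^k<(5k)^{2k-3}$, it follows that $(5k)^kn<2^T$. So Theorem~\ref{Thm:Coeff} applies, and Proposition~\ref{Prop:Reduction} gives
\[
\Delta(j,k)\le2n-1\le\frac qk\bigl(j+4k-3+2(k-1)T\bigr)+1\le\frac qk\,j+2qT .\qedhere
\]
\end{proof}

\section{Reduction of the lower bound to coefficients}

Let $G=V\rtimes\sym_k$ be the group of signed permutations. It permutes the orthants, so it acts on $U$. It also acts freely on the Stiefel manifold $X$ of orthonormal frames $u=(u_1,\dots,u_k)$ in $\R^d$.

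\subsection{From equivariant maps to masses}
In this subsection $J\geq 2$, $d\ge k$ and $e\ge0$ are integers with
\begin{equation}\label{Eq:Range}
kd\le qJ+e\qquad\text{and}\qquad J>2k(e+q+k^2).
\end{equation}
A real Schwartz function $\nu$ on $\R^d$ defines a smooth $G$-map $b^\nu\colon X\to U$ with coordinates
\[
b^\nu_a(u)=\int_{\R^d}\nu(x)\prod_{i\in a}\sgn\langle u_i,x\rangle\,\dd x\qquad(\emptyset\ne a\subseteq[k]).
\]

\begin{definition}
A compact $G$-invariant set $Z\subseteq X$ is \emph{separated} if the spans of any two frames from different orbits in $Z$ meet only in $0$.
\end{definition}

\begin{lemma}\label{Lem:Approx}
If $Z$ is separated, then every continuous $G$-map $\tau\colon Z\to U$ is a uniform limit of maps $b^\nu|_Z$.
\end{lemma}
\begin{proof}
Let $1\le r\le k$. It suffices to approximate the coordinates $\tau_a$ with $|a|=r$ by a map $b^\nu$ whose coordinates with $|a|<r$ vanish on $Z$. We can then correct the coordinates for $r=1,\dots,k$ in turn. We may use complex $\nu$ and pass to the real part.

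The Fourier transform of $\sgn$ is a nonzero multiple of the principal value of $1/\xi$. Hence, with constants $\gamma_{|a|}\ne0$,
\[
b^\nu_a(u)=\gamma_{|a|}\ \mathrm{p.v.}\!\int_{\R^a}\hat\nu\Bigl(\sum_{i\in a}\xi_iu_i\Bigr)\prod_{i\in a}\frac{\dd\xi_i}{\xi_i}.
\]
Let $C_r$ be the closed cone of all $\sum_i\xi_iu_i$ with $u\in Z$ and at most $r$ nonzero $\xi_i$. Suppose that $\hat\nu$ is supported in a fixed compact set disjoint from $C_{r-1}$. Then $b^\nu_a$ vanishes on $Z$ for $|a|<r$. For $|a|=r$ and $u\in Z$ the $|\xi_i|$ are bounded from below on the support, so $b^\nu_a|_Z$ depends continuously on $\hat\nu$ in the uniform norm.

Choose an odd continuous function $\chi$ with compact support in $\R\setminus\{0\}$ and $\int\chi(\xi)\,\dd\xi/\xi=1$. Define a function on $C_r$ by
\[
\sum_{i\in a}\xi_iu_i\longmapsto\gamma_r^{-1}\tau_a(u)\prod_{i\in a}\chi(\xi_i)\qquad(u\in Z,\ |a|=r).
\]
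It is well defined because $Z$ is separated and $\tau$ is equivariant. It is continuous because the parametrization of $C_r$ is proper. Its support is compact and disjoint from $C_{r-1}$. Extend it to a continuous function with compact support in $\R^d\setminus C_{r-1}$, and let $\hat\nu$ be a sufficiently fine mollification.
\end{proof}

\begin{lemma}\label{Lem:Generic}
Let $s\colon X\to U^{J-1}$ be a smooth $G$-map. For a dense set of tuples $(\nu_1,\dots,\nu_{J-1})$ of Schwartz functions, the zero set of $s+(b^{\nu_1},\dots,b^{\nu_{J-1}})$ is separated.
\end{lemma}
\begin{proof}
Consider the pairs $(u,u')$ of frames in different orbits whose spans meet in dimension $r\ge1$ and which share exactly $p$ vectors up to sign. Then $p\le\min(r,k-1)$. These pairs form a semialgebraic set, and hence a finite union of manifolds, of dimension at most $(2k-r)d+2k^2$.

For such a pair, the linear map $\nu\mapsto(b^\nu(u),b^\nu(u'))$ has rank at least $R:=2q-(2^p-1)$. To see this, note that a linear relation between its coordinates is an identity almost everywhere between a function of the signs of the $\langle u_i,x\rangle$ and a function of the signs of the $\langle u_i',x\rangle$, both with mean zero. If $u_i$ is not shared, the second function does not jump at generic points of $u_i^\perp$. So the first function depends only on the $p$ shared signs, and the relations form a space of dimension at most $2^p-1$.

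The number $rq/k-(2^p-1)$ is positive, hence at least $1/k$. With~\eqref{Eq:Range} we get
\[
R(J-1)\ge\Bigl(2q-\frac{rq}k\Bigr)J+\frac Jk-2q>(2k-r)d+2k^2 .
\]
Near any given pair, some $R$ of the coordinates remain independent on a fixed finite-dimensional space of Schwartz functions. By parametric transversality, after almost every perturbation from this space no nearby pair of the same type consists of two zeros. Cover the pairs of each type by countably many compact sets that are small enough for this argument. For each of them the perturbations without such a pair form an open dense set. Baire's theorem finishes the proof.
\end{proof}

\begin{proposition}\label{Prop:Realize}
Assume~\eqref{Eq:Range}. If there is a continuous $G$-map $X\to U^J\setminus\{0\}$, then $\Delta(J+1,k)>d$.
\end{proposition}
\begin{proof}
Let $(s_1,\dots,s_J)$ be such a map, which we may take to be smooth. We replace its components by maps of the form $b^\nu$, one at a time. Suppose that $s_1,\dots,s_{i-1}$ already have this form. By Lemma~\ref{Lem:Generic}, we can add maps $b^\nu$ to the components other than $s_i$ so that their common zero set $Z$ is separated. We choose these maps so small that the whole map still has no zero. Then $s_i$ has no zero on $Z$. By Lemma~\ref{Lem:Approx}, some $b^\nu$ has no zero on $Z$ either, and we put it in place of $s_i$.

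In the end we have maps $b^{\nu_1},\dots,b^{\nu_J}$ without a common zero. Take the standard Gaussian and the $J$ masses with densities $\nu_i(x)+C(1+|x|)^{-d-1}$, where $C$ is large. Hyperplanes that equipart the Gaussian pass through the origin, and their unit normals form a frame $u\in X$. They equipart every radial density. So they equipart the $i$-th mass only if $b^{\nu_i}(u)=0$, and there is no common equipartition. Equipartitions of projected masses pull back, so no smaller dimension suffices either.
\end{proof}

\subsection{Construction of equivariant maps}
A vector bundle $\zeta$ over a finite complex $K$ has a stable cohomotopy Euler class $\gamma(\zeta)\in\pi^0(K^{-\zeta})$, which is multiplicative in $\zeta$. If $\dim K<2(\operatorname{rank}\zeta-1)$, then $\gamma(\zeta)$ vanishes exactly if $\zeta$ has a section without zeros; see~\cite[Part~II, \S4]{CJ}.

Fix $e\ge0$. Let $\hh$ be the $2$-local sphere spectrum with its homotopy groups above degree $e$ killed. This is a commutative ring spectrum. Let $\kappa$ be $e+1$ times the dyadic valuation of $|G|$.

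Let $H$ be a subgroup of $G$. Its cohomology in positive degrees is annihilated by $|G|$. So the Postnikov filtration shows that $2^\kappa$ annihilates $\hh^n(BH)$ for $n>0$. For the same reason $2^\kappa$ annihilates $[BH,B\mathrm{GL}_1\hh]$, the group that contains the obstruction to $\hh$-orientability~\cite{May}. Thus the $2^\kappa$-fold sum of any vector bundle over $BH$ is $\hh$-orientable.

Let $\varepsilon\in\hh^{2^\kappa q}(BG)$ be an Euler class of $U^{2^\kappa}$. Choose an Euler class in $\hh^{2^\kappa}(B\Z/2)$ of $2^\kappa$ copies of the sign representation, and let $z_1,\dots,z_k\in\hh^{2^\kappa}(BV)$ be its pullbacks along the $k$ projections. Put
\[
\theta=\tr_V^G\bigl(z_1z_2^2\cdots z_k^{2^{k-1}}\bigr)\in\hh^{2^\kappa q}(BG).
\]
The restriction of this transfer to $BV$ is $P(z_1,\dots,z_k)$. All these classes have even degree, so they commute.

\begin{lemma}\label{Lem:Transfer}
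There is an integer $t=O_k(e+1)$ with $\varepsilon^{2^t}=\theta^{2^t}$.
\end{lemma}
\begin{proof}
We first show that $y=\varepsilon-\theta$ maps to zero in $H^*(BH;\F_2)$ for every elementary abelian $2$-subgroup $H\subseteq G$. For $H\subseteq V$ this follows from~\eqref{Eq:Moore}.

Let $H\not\subseteq V$. By the double coset formula, $\theta$ restricts to a sum of transfers from the proper subgroup $H\cap V$. These vanish in $H^*(BH;\F_2)$. The class $\varepsilon$ restricts to zero if $U^H\ne0$. If we had $U^H=0$, then $H$ would act transitively on the orthants. Being abelian, it would act freely on them and have rank $k$. An elementary abelian $2$-subgroup of rank $k$ in $O(k)$ is generated by reflections. But each reflection in $G\setminus V$ fixes an orthant, so we would get $H\subseteq V$.

By Quillen's theorem~\cite{Quillen}, a class in $H^*(BG;\F_2)$ that vanishes on all elementary abelian $2$-subgroups is nilpotent. As this ring is Noetherian, its nilradical is a nilpotent ideal. So for some $C_0=C_0(k)$ the image of $y^{C_0}$ in $H^*(BG;\Z_{(2)})$ is divisible by $2$. Hence for some $C=C(k)$ the image of $y^C$ is zero.

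If $y^C$ has degree $n$, it therefore vanishes on the $n$-skeleton of $BG$. Then $y^{C(e+1)}$ vanishes on the skeleton of dimension $n(e+1)+e$. Since $\hh$ has no homotopy above degree $e$, we get $y^{C(e+1)}=0$. Take $t=\kappa+\lceil\log_2(C(e+1))\rceil$. Then $2^\kappa$ divides $\binom{2^t}{i}$ for $0<i<C(e+1)$, and so $(\theta+y)^{2^t}=\theta^{2^t}$.
\end{proof}

\begin{proposition}\label{Prop:Map}
Assume~\eqref{Eq:Range}, and let $m$ be the integer with
\[
2^{\kappa+t}(km+1)\le J<2^{\kappa+t}(km+k+1).
\]
If $m$ is positive and has at least $2\kappa$ isolated positions, then there is a continuous $G$-map $X\to U^J\setminus\{0\}$.
\end{proposition}
\begin{proof}
Let $n=\lceil d/2^\kappa\rceil$. The map $u\mapsto u_i$ is a section of $L_{\{i\}}^{\oplus d}$ without zeros, so $z_i^n$ vanishes on $X/V$.

Consider a monomial of $P^{2^tkm}$ whose exponents $2^tqm+\alpha_i$ are all less than $n$. We have $n-1<d/2^\kappa\le2^tq(m+3)$, so $\alpha_i\le3q2^t$. As $\sum_i\alpha_i=0$, we get $\|\alpha\|_\infty\le3kq2^t\le2^{t+w-1}$. By Proposition~\ref{Prop:Divisible}, the coefficient of this monomial is divisible by $2^\kappa$. Hence $P(z)^{2^tkm}$ vanishes on $X/V$. By Lemma~\ref{Lem:Transfer} and the projection formula,
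\[
\varepsilon^{2^t(km+1)}=\tr_V^G\Bigl(z_1z_2^2\cdots z_k^{2^{k-1}}P(z)^{2^t(km+1)-1}\Bigr),
\]
and so this class vanishes on $X/G$.

It is the Euler class of a summand of the bundle $\zeta=U^J$ over $X/G$. Thus $\gamma(\zeta)$ maps to zero in $\hh^0((X/G)^{-\zeta})$. The spectrum $(X/G)^{-\zeta}$ has cells of dimension at most $kd-qJ\le e$, so $\gamma(\zeta)$ is zero after localization at $2$.

Let $p$ be an odd prime and $H$ a Sylow $p$-subgroup of $G$, possibly trivial. It is not transitive on the $2^k$ orthants. So $U^H\ne0$, and $\gamma(\zeta)$ vanishes on $X/H$. Restriction followed by transfer is multiplication by $[G:H]$ plus a nilpotent element. So $\gamma(\zeta)$ is also zero after localization at $p$.

Therefore $\gamma(\zeta)=0$. By~\eqref{Eq:Range} we have $\dim X<2(qJ-1)$, so $\zeta$ has a section without zeros.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Thm:Main}~\eqref{Main:Lower}]
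Let $\lambda$ be a large integer and $2^\lambda\le J<2^{\lambda+1}$. Put $e=\lfloor c\lambda\rfloor$ and $d=\lfloor(qJ+e)/k\rfloor$, where $c=c(k)>0$ is so small that $\kappa+t\le\lambda/2$. Then~\eqref{Eq:Range} holds.

As $J$ varies, the integer $m$ of Proposition~\ref{Prop:Map} runs through at least $2^{\lambda/2}/k$ consecutive values. All but the two extreme ones occur equally often. So the lowest $\lfloor\lambda/3\rfloor$ binary digits of $m$ are uniformly distributed, up to an error $o(1)$ in total variation. Split these digits into blocks of length $2w+1$. A uniformly random block equals $0^w10^w$ with probability $2^{-2w-1}$. By the law of large numbers, for all but $o(2^\lambda)$ values of $J$ the number $m$ has at least $c'\lambda$ isolated positions, where $c'>0$ depends only on $w$.

Choose $c$ so small that also $2\kappa\le c'\lambda$. For these $J$ and $j=J+1$, Propositions~\ref{Prop:Map} and~\ref{Prop:Realize} give
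\[
\Delta(j,k)\ge d+1>\frac qk\,j+\frac{e-q}{k}.
\]
This proves the claim with $c_k=c/(2k)$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{Cor:Main}]
Let $k$ be large and $s=\lceil3\log_2k\rceil$. The Hadwiger--Ramos inequality and Theorem~\ref{Thm:Main}~\eqref{Main:Upper} give
\[
\Delta(j,k)\le\Delta(2^sj,k-s)\le\frac{2^kj}{k-s}+\frac{2^{k+1}}{k^3}\bigl(\log_2j+s+3k\log_2(5k)\bigr).
\]
Together with the Avis--Ramos bound this proves (1) and~(3). For bounded $k$ the ratio in~(2) tends to one by Theorem~\ref{Thm:Main}~\eqref{Main:Upper}, so (2) follows as well. For~(4) use $\Delta(1,17)\le\Delta(2^{12},5)$. The remaining items are immediate from Theorem~\ref{Thm:Main}.
\end{proof}

\end{document}
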